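\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\rs}{\widehat{\mathbb C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\oE}{\overline{E}{}}
\newcommand{\qd}{{q^\vee}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ARCdim}{ARCdim}
\DeclareMathOperator{\modulus}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{citethm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

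\begin{document}

\title[Obstructions and conformal dimension]{Obstructions, computability, and the conformal dimension of Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a hyperbolic critically finite rational map and let $q>1$. We prove that the Ahlfors-regular conformal dimension of the Julia set of $f$ exceeds $q$ if and only if $f$ has a \emph{$q$-obstruction}. This is a finite combinatorial object which generalizes a Thurston obstruction by allowing a graph in place of a curve. It follows that the conformal dimension is computable from the combinatorics of~$f$.

We also show that the dimension, if greater than~$1$, is realized either by a multi-curve or by a small Julia set which is a Sierpi\'nski carpet with the combinatorial Loewner property. In particular, every such carpet Julia set without periodic curves has this property. No symmetry is assumed.
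\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $f$ be a hyperbolic, critically finite rational map with Julia set $J_f$. (Any hyperbolic rational map with connected Julia set is quasi-symmetrically conjugate, on its Julia set, to such an~$f$ \cite{McM}.) The \emph{Ahlfors-regular conformal dimension} $\ARCdim(J_f)$ is the infimum of the dimensions of the Ahlfors-regular spaces quasi-symmetric to~$J_f$. By W.~Thurston's rigidity theorem it depends on only a finite amount of topological data. We consider the problem of recovering the number from the data.

Half of this problem is solved. Pilgrim and D.~Thurston \cite{PT} bound $\ARCdim(J_f)$ from above by exhibiting one map of small energy between finite graphs, and such bounds come arbitrarily close to the truth; see Proposition~\ref{prop:upper} and \cite{N1,N2}. Their lower bounds come from multi-curves or from counting disjoint curves. For example, for
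\begin{equation}\label{eq:bary}
 f(z)=\frac4{27}\,\frac{(z^2-z+1)^3}{z^2(z-1)^2}
\end{equation}
they place the dimension between $1.63$ and $1.75$. Multi-curves give nothing here, as there are only three post-critical points, and they do not expect the counting bound to be sharp in general. To our knowledge, no general procedure was known whose lower bounds converge. This paper supplies one.

\subsection{Combinatorial encoding}
Fix a finite forward-invariant subset $P$ of the Fatou set containing the critical values. We assume $\#P\ge3$, which excludes only the maps $z^{\pm d}$. Put
\[
 P_n=f^{-n}(P),\qquad S_n=\rs-P_n .
\]
Then $S_{n+1}\subset S_n$, and $f\colon S_{n+1}\to S_n$ is a covering. For a finite graph $H\subset S_0$ we write $H_n=f^{-n}(H)$, with the lifted vertices and edges. If $G_0$ is a spine of $S_0$, then $f$ and the inclusion induce maps $\pi,\phi\colon G_1\rightrightarrows G_0$. This pair is the \emph{virtual endomorphism} which encodes $f$ in \cite{T2,PT}.

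\subsection{Obstructions}
A map between graphs is \emph{cellular} if it sends vertices to vertices and edges to edge paths, possibly constant. Given graphs $H,H'\subset S_0$, a \emph{transfer} is a cellular map $H\to H'$ which is homotopic in $S_0$ to the inclusion of~$H$. A \emph{random} map is a formal convex combination of finitely many maps, its \emph{samples}. The \emph{load} $n_\sigma(e)$ of a random cellular map $\sigma$ is the expected number of times it runs over the edge~$e$. Let $\qd=q/(q-1)$.

\begin{definition}
Let $q>1$. A \emph{$q$-obstruction} for $f$ consists of a finite connected graph $H\subset S_0$ which is not null-homotopic, an integer $n\ge1$, and a random transfer $\sigma\colon H\to H_n$ such that
\[
 \sum_{e\text{ an edge of }H_n} n_\sigma(e)^{\qd}<1 .
\]
\end{definition}

\begin{example}\label{ex:curve}
Let $H$ be a simple closed curve with one edge. Suppose the components of $H_n$ isotopic to $H$ cover it with degrees $d_1,\dots,d_s$, and put $\Lambda=\sum d_j^{1-q}$. Choose the $j$th component with probability $d_j^{1-q}/\Lambda$. The sum above is then $\Lambda^{1-\qd}$, so we have a $q$-obstruction when $\Lambda>1$.

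More generally, let $\Gamma$ be a \emph{multi-curve}: a set of disjoint, pairwise non-isotopic simple closed curves in $S_0$, none null-homotopic. We allow peripheral curves. Consider the matrix whose $(c,c')$ entry is the sum of $\deg^{1-q}$ over the components of $f^{-1}(c')$ isotopic to~$c$, and let $\lambda_q(f,\Gamma)$ be its spectral radius. For $q=2$ this is W.~Thurston's matrix. If $\lambda_q(f,\Gamma)>1$, then some power of the matrix has a diagonal entry greater than~$1$, so $f$ has a $q$-obstruction.
\end{example}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $f$ be a hyperbolic critically finite rational map and let $q>1$. Then $q<\ARCdim(J_f)$ if and only if $f$ has a $q$-obstruction.
\end{theorem}

\subsection{Outline}
In \S\ref{sec:energies} we recall graph energies and prove the easy half of Theorem~\ref{thm:main}.

For the other half we compare two sub-multiplicative sequences. The first, $E_n$, is the energy used in \cite{PT}. It is large when \emph{some} curve can be spread thinly over~$G_n$. The second, $F_n$, is introduced in \S\ref{sec:sections}. It is small when \emph{all} curves can be, and $F_n<1$ gives an obstruction. The key estimate, Proposition~\ref{prop:key}, says that if $F_n$ does not decay, then the loops around the points of $P$ are responsible. It uses the inequality $\ARCdim(J_f)<2$ through the conjugate exponent~$\qd$.

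If $E_nF_n$ is unbounded, planar duality then produces an invariant family of arcs which the extremal curves for $E_n$ almost never cross. Cutting along the arcs, we pass to a multi-curve or to a map with fewer marked points (\S\ref{sec:unbounded}). If $E_nF_n$ is bounded, then $q$ equals the conformal dimension (\S\ref{sec:bounded}). The proofs are assembled in \S\ref{sec:proofs}.

\subsection{Applications}

\subsubsection{Computability}

\begin{theorem}\label{thm:compute}
There is an algorithm which, given a virtual endomorphism encoding a hyperbolic critically finite rational map $f$ and a rational $\varepsilon>0$, returns an interval of length less than $\varepsilon$ containing $\ARCdim(J_f)$.
\end{theorem}

\subsubsection{Where the dimension comes from}
A compact, arcwise connected, doubling space has the \emph{combinatorial $q$-Loewner property} \cite{Kl,BK} if the following holds. For disjoint non-degenerate continua $A,B$, and at all scales below their diameters, the combinatorial $q$-modulus of the curves joining them is bounded above and below by positive decreasing functions of
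\[
 \Delta(A,B)=\dist(A,B)/\min(\diam A,\diam B),
\]
and the upper bound tends to $0$ as $\Delta\to\infty$. This property is a quasi-symmetry invariant.

A \emph{small map} of $f$ is the return map to a periodic subsurface of $S_0$; see \S\ref{subsec:small}. It is again a hyperbolic rational map, and $f$ is a small map of itself. Both small maps and multi-curves bound $\ARCdim(J_f)$ from below. One of these bounds is always sharp, in the following strong sense.

\begin{theorem}\label{thm:structure}
Suppose $Q=\ARCdim(J_f)>1$. Then at least one of the following holds.
\begin{enumerate}
\item There are a multi-curve $\Gamma$ and an iterate $f^r$ with $\lambda_Q(f^r,\Gamma)=1$.
\item There is a small map $g$ with $\ARCdim(J_g)=Q$ whose Julia set is a Sierpi\'nski carpet with the combinatorial $Q$-Loewner property.
\end{enumerate}
\end{theorem}

\begin{maincor}\label{cor:clp}
Suppose $\ARCdim(J_f)>1$, and no non-peripheral, non-trivial simple closed curve in $S_0$ is isotopic to a component of one of its iterated preimages. Then $J_f$ is a Sierpi\'nski carpet with the combinatorial Loewner property.
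\end{maincor}

Carpet Julia sets have dimension greater than $1$ \cite[Theorems B and C]{PT}. So the corollary applies to every one with $\#P=3$, and in particular to~\eqref{eq:bary}.

\subsection{Related work}
The matrices of Example~\ref{ex:curve} go back to Bonk, Geyer and Pilgrim. That they give lower bounds is due to Ha\"issinsky and Pilgrim \cite{HP}; see also \cite[\S7]{T2}. Park \cite{Park} determined when $\ARCdim(J_f)=1$. Dudko, Hlushchanka and Schleicher \cite{DHS} cut a rational map into carpet pieces and crochet pieces, and a formula in the spirit of Theorem~\ref{thm:structure} is expected in that circle of ideas. We do not use their decomposition. For hyperbolic groups that split over elementary subgroups, the corresponding formula is due to Carrasco and Mackay \cite{CM}.

For the square carpet, Bourdon and Kleiner \cite{BK} proved two-sided multiplicative estimates for modulus, and Kwapisz \cite{Kw} used dual graphs to get numerical lower bounds. These arguments rely on reflection symmetry, as do the examples of the combinatorial Loewner property in \cite{BK}.

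Iterating a random transfer resembles the replacement flows of Anttila and Eriksson-Bique \cite{AEB}. The idea that wide families of arcs become invariant in a limit is borrowed from Kahn's work on renormalization \cite{Kahn}.

\subsection{Notation}
We put $Q=\ARCdim(J_f)$ and $d=\deg f$. For a weighted or random cellular map $\gamma$ we write
\[
 \norm{\gamma}=\norm{n_\gamma}_{\ell^{\qd}},\qquad \norm{\gamma}_q=\norm{n_\gamma}_{\ell^q}.
\]
Distinct random maps are sampled independently. A \emph{weighted curve} is a finite positive combination of closed curves, not necessarily simple. An \emph{arc} in $S_k$ is a path with ends in $P_k$ and interior in $S_k$, taken up to homotopy through such paths. It is \emph{essential} if it cannot be homotoped into a small neighborhood of a puncture. Geometric intersection number is written $i(\cdot,\cdot)$.

Constants implicit in $\lesssim$ may depend on $f$, $P$, $q$ and graphs chosen at level~$0$, but never on the level~$n$. Further dependence is shown by subscripts.

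\section{Energies and transfers}\label{sec:energies}

This section collects the results we quote and proves that obstructions give lower bounds.

\subsection{Energies}
All edges have length $1$. Let $G_0$ be a spine of $S_0$, let $\phi^n_k\colon G_n\to G_k$ be the map induced by $G_n\subset S_k$, and put $\phi^n=\phi^n_0$. Define
\[
 E_n=E^q_q[\phi^n]=\inf_{\psi\simeq\phi^n}\ \operatorname*{ess\,sup}_{y\in G_0}\Bigl(\sum_{\psi(x)=y}|\psi'(x)|^{q-1}\Bigr)^{1/q}.
\]
For a weighted curve $\gamma$ on $G_n$, let $\gamma^k$ be the reduced weighted curve on $G_k$ homotopic to it in $S_k$.

\begin{citethm}[{D.~Thurston \cite{T1,T2}; see \cite[\S\S1.3, 4]{PT}}]\label{thm:thurston}
\leavevmode
\begin{enumerate}
\item We have $E_n=\sup_\gamma\norm{\gamma^0}/\norm{\gamma}$ and $\norm{\gamma^k}\le E_{n-k}\norm{\gamma}$.
\item We have $E_{n+k}\le E_nE_k$. The number $\oE^q(f)=\lim E_n^{1/n}=\inf E_n^{1/n}$ is independent of the spine and non-increasing in~$q$.
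\item These statements hold for any branched self-cover of $(S^2,P)$. If it has degree at least $2$ and every cycle in $P$ contains a critical point, then it is equivalent to a rational map if and only if $\oE^2<1$.
\end{enumerate}
\end{citethm}

For any finite graph $W\subset S_0$ we also use the \emph{harmonic energy}
\[
 \cE(W)=\inf_\psi\sum_{e\text{ an edge of }W}\ell(\psi(e))^q ,
\]
where $\psi\colon W\to G_0$ runs over the piecewise linear maps homotopic in $S_0$ to the inclusion, and $\ell$ is length. It is additive over components. By H\"older's inequality, Theorem~\ref{thm:thurston}(1) and a change of variables,
\begin{equation}\label{eq:harmonic}
 E_n^q\le\cE(G_n)\lesssim E_n^q .
\end{equation}
Lifting $\psi$ and composing with $\phi$ gives $\cE(f^{-1}W)\lesssim\cE(W)$, uniformly in~$W$.

\subsection{Combinatorial modulus}\label{subsec:modulus}
We use the following facts from \cite[\S\S2.7, 3, 5.6, 6.1, 7.5]{PT}. After replacing $f$ by an iterate, we may take $\phi$ to be $\frac12$-Lipschitz and $\phi^n_k$ to be a composition of its lifts.
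\begin{itemize}
\item The set $J_f$ is the inverse limit of the $G_n$. There are maps $s_n\colon G_n\to J_f$ whose compositions with the projections $J_f\to G_n$ move points a bounded distance.
\item The preimages in $J_f$ of the stars of the edges of $G_n$ form a cover $\cV_n$. For a \emph{visual metric}, these sets are uniformly round, of diameter comparable to $\theta^n$ for some $\theta<1$. This metric is doubling, linearly connected, and quasi-symmetric to the spherical one, and $f$ is locally a homothety for it.
\item For a curve family, $\modulus_q(\cdot,\cV_n)$ is the least value of $\sum\rho^q$ over the \emph{admissible} $\rho\colon\cV_n\to[0,\infty)$, those whose sum over the sets meeting any one curve is at least~$1$. Let $\Gamma_\delta$ be the family of curves of diameter at least~$\delta$. For small $\delta$, the sequence $\modulus_q(\Gamma_\delta,\cV_n)$ tends to $0$ if $q>Q$ and is unbounded if $q<Q$.
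\end{itemize}
The last statement rests on \cite{Car} and \cite[Corollary 3.7]{BK}.

\begin{proposition}\label{prop:upper}
We have $\oE^q(f)<1$ if and only if $q>Q$. In particular, $Q<2$.
\end{proposition}

This is implicit in \cite{PT} and is also proved in \cite{N1,N2}.

\begin{proof}
By \cite[Theorem A]{PT} we have $\oE^Q=1$, so $\oE^q\ge1$ for $q\le Q$.

Let $q>Q$, let $\delta$ be small and $n$ large, and let $\rho$ be admissible for $\Gamma_\delta$. Regard $\rho$ as a function on the edges of $G_n$, and let $\hat\rho(e)$ be its sum over a suitable neighborhood of $e$ of bounded radius. Consider an edge path in $G_n$ whose image in $G_0$ has diameter at least $1/4$. The map $s_n$ sends it into $\Gamma_\delta$, so its $\hat\rho$-length is at least~$1$. A closed curve $\gamma$ contains one such subpath for each edge traversed by $\gamma^0$, and these do not overlap. Hence $\norm{\gamma^0}\le\sum\hat\rho\,n_\gamma\lesssim\norm{\rho}_{\ell^q}\norm{\gamma}$ for all weighted curves. Thus $E_n\to0$.
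\end{proof}

\subsection{Lifting transfers}
Let $\sigma\colon H\to H'$ be a transfer. Lifting its homotopy under $f^k$ gives a cellular map $\sigma_k\colon H_k\to H'_k$ which covers $\sigma$ and is homotopic in $S_k$ to the inclusion. We lift random transfers sample by sample.

\begin{lemma}\label{lem:lift}
Let $\sigma\colon H\to H'$ be a random transfer and $\gamma$ a weighted or random cellular map to $H_k$. Then $\norm{\sigma_k\circ\gamma}\le\norm{\sigma}\,\norm{\gamma}$. More generally, for any partition of the edges of $H$ into sets $X$,
\[
 \norm{\sigma_k\circ\gamma}\le\sum_X\norm{\sigma|_X}\cdot\norm{n_\gamma|_{f^{-k}X}}_{\ell^\qd}.
\]
\end{lemma}

\begin{proof}
Fix an edge $e$ of $H'$. Each passage of a sample over $e$, made by an edge $h\in X$, determines by path lifting a bijection between the lifts of $h$ and the lifts of~$e$. So on the lifts of $e$, the contribution of $X$ to the load of $\sigma_k\circ\gamma$ is a positive combination of permuted restrictions of $n_\gamma|_{f^{-k}X}$. The coefficients add up to $n_{\sigma|X}(e)$. This contribution therefore has norm at most $n_{\sigma|X}(e)\,\norm{n_\gamma|_{f^{-k}X}}_{\ell^\qd}$. Now take the $\ell^\qd$ norm over $e$ and sum over~$X$.
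\end{proof}

We will often apply the lemma to a fixed transfer. For example, there are transfers $G_1\to G_0$ and $G_0\to G_1$, since both graphs surject onto $\pi_1(S_0)$. So a weighted curve can be moved from $G_n$ to $G_{n\pm1}$ by a homotopy in $S_0$, at the cost of a bounded factor in its norm.

\begin{proposition}\label{prop:sound}
If $f$ has a $q$-obstruction, then $q<Q$.
\end{proposition}

\begin{proof}
Let $\sigma\colon H\to H_n$ be the obstruction, and $c$ a closed edge path in $H$ which is non-trivial in $S_0$. Apply to $c$ the maps $\sigma,\sigma_n,\dots,\sigma_{(m-1)n}$, followed by the lift of a fixed transfer $H\to G_0$. The result is a random curve on $G_{mn}$, homotopic to $c$, of norm $\lesssim\norm{\sigma}^m$. So $E_{mn}\to\infty$, and $q\le Q$ by Proposition~\ref{prop:upper}. Finally, $\sigma$ is also an obstruction for slightly larger exponents.
\end{proof}

\subsection{Subsurfaces and small maps}\label{subsec:small}
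The \emph{hull} of a connected graph or compact subsurface in $S_0$ is the union of a regular neighborhood with those complementary disks that miss~$P$. It carries the same homotopy classes of curves. We call the set \emph{trivial}, \emph{annular} or \emph{large} according as its hull is a disk, an annulus, or neither. Disjoint non-trivial sets have disjoint hulls.

For a graph $H\subset S_0$, possibly disconnected, let $Z(H)$ be the set of free homotopy classes in $S_0$ of closed curves in~$H$. The following is standard.

\begin{lemma}\label{lem:dcc}
The set $Z(H)$ determines, up to isotopy, the hulls of the large components of $H$ and the set of boundary curves of the hulls of the non-trivial components. Every decreasing sequence of sets of the form $Z(H)$ is eventually constant.
\end{lemma}

\begin{proof}
If $Z(H')\subset Z(H)$, then each non-trivial hull of $H'$ is isotopic into a hull of $H$, as one sees from a curve that fills it. An annulus that is isotopic both into a subsurface and off it is parallel to its boundary. This gives the first claim.

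Along a decreasing sequence, the total $|\chi|$ of the large hulls does not increase. Once it is constant, their number does not decrease, and it is bounded. So the large hulls stabilize. From then on the finite set of boundary curves can only shrink.
\end{proof}

A large hull $Y$ is \emph{periodic} if for some $r\ge1$ a component $Y'$ of $f^{-r}(Y)$ has hull isotopic to~$Y$. After an isotopy of $f^r$ relative to $P$, we may assume that $Y'$ is $Y$ minus some disks. Mark one point in each component of $\rs-Y$, and extend $f^r\colon Y'\to Y$ by coning over the components of $\rs-Y'$. The resulting branched self-cover $g$ of $(S^2,P')$ is the \emph{small map}. We have $3\le\#P'\le\#P$, and $\#P'=\#P$ only if $Y$ carries every curve in $S_0$.

The covering $g^m\colon g^{-m}(Y)\to Y$ is, up to isotopy, a restriction of $f^{mr}$. Since $\pi_1(Y)$ injects into $\pi_1(S_0)$, reduced lengths of curves in the two groups are comparable. Theorem~\ref{thm:thurston}(1) and Lemma~\ref{lem:lift} therefore give
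\[
 \oE^q(g)\le\oE^q(f)^r\qquad\text{for all }q>1 .
\]
In particular $\oE^2(g)<1$. Testing on peripheral loops shows that every cycle in $P'$ contains a critical point. So $g$ is equivalent to a hyperbolic rational map, which we also call $g$, and $\ARCdim(J_g)\le Q$.

Graphs, curves and subsurfaces in $S^2-P'$ can be isotoped into~$Y$. In this way an obstruction for $g$ is an obstruction for $f$, and a small map of $g$ is a small map of~$f$. Likewise $\lambda_q(g^s,\Gamma)\le\lambda_q(f^{rs},\Gamma)$.

\section{Sections and dual paths}\label{sec:sections}

From here until the end of \S\ref{sec:bounded} we fix $q$ with $1<q\le Q$. Then
\[
 E_n\ge1\ \text{ for all }n,\qquad\text{and}\qquad \oE^{\qd}(f)<1\ \text{ because }\qd>2 .
\]

\subsection{Model graphs}
Pick $v_0\in P$. Let $T_0$ be an embedded star with vertex set $P$ and center $v_0$, and let the spine $G_0$ be the dual rose. Then $T_n=f^{-n}(T_0)$ has vertex set $P_n$ and is dual to $G_n$. We identify their edge sets. By H\"older's inequality, a weighted curve $\gamma$ on $G_n$ and a random edge path $\beta$ in $T_n$ cross at most
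\begin{equation}\label{eq:holder}
 \sum_e n_\gamma(e)\,n_\beta(e)\le\norm{\gamma}\,\norm{\beta}_q
\end{equation}
times on average.

We need one more graph $K_0\subset S_0$. It has a vertex $x_v$ near each $v\in P$, and edges of three kinds:
\begin{itemize}
\item a \emph{loop} at $x_v$, which is a small circle around $v$;
\item a \emph{tail}, which is a half-open edge from $x_v$ to the puncture $v$;
\item for $v\ne v_0$, a \emph{spoke} from $x_{v_0}$ to $x_v$, parallel to an edge of $T_0$ and crossing $G_0$ once.
\end{itemize}
We use the same names for their lifts in $K_n$. Each face of $G_n$ contains one circle made of loops, and each edge of $G_n$ is crossed by one spoke.

In a transfer $K_0\to K_n$, we require that each tail go to an edge path ending in a tail, and that the homotopy fix the ends at~$P$. Tails are not used otherwise. Lemma~\ref{lem:lift} holds for these transfers, with the same proof. There are fixed transfers in both directions between $G_0$ and the compact part of $K_0$. So curves can be moved between $G_n$ and $K_n$ at bounded cost.

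\begin{definition}
Let $F_n$ be the infimum of $\norm{\sigma}$ over the random transfers $\sigma\colon K_0\to K_n$. For $v\in P$, let $D_n(v)$ be the infimum of $\norm{\gamma}$ over the random closed curves on $G_n$ homotopic in $S_0$ to the loop around~$v$. Put $D_n=\max_vD_n(v)$.
\end{definition}

These numbers are finite, as $K_n$ and $G_n$ surject onto $\pi_1(S_0)$. By Lemma~\ref{lem:lift},
\[
 F_{n+k}\le F_nF_k,\qquad D_n\lesssim D_{n+1}.
\]
If $F_n<1$ for some $n$, then deleting the tails gives a $q$-obstruction.

\subsection{Peripheral loops control all transfers}

\begin{proposition}\label{prop:key}
There are constants $C_k$ and $\varepsilon_k$, with $\varepsilon_k\to0$ exponentially, such that for all $n$ and~$k$,
\[
 F_{n+k}\le\varepsilon_kF_n+C_kD_n .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. There is a random transfer $\sigma'\colon K_0\to K_n$ whose restriction to the loops has norm $\lesssim D_n$, and whose restriction to the spokes and tails has norm $\lesssim F_n$.}

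Take nearly optimal $\sigma$ and $\gamma_v$ in the definitions of $F_n$ and $D_n(v)$, and fix samples. Let $X\subset K_0$ be the tree of spokes and tails. Lift $X$ to the universal cover of $S_0$. Its tails end at cusps $\tilde v$, and the loops determine parabolic deck transformations $g_v$ fixing them. Lift $\sigma|_X$ along its homotopy. The image is connected and runs out to every~$\tilde v$.

The curve $\gamma_v$ has a $g_v$-invariant lift, which separates $\tilde v$ from all other cusps. So this lift meets the lifted image of $X$, at some vertex $\tilde z_v$. Let $\kappa_v$ be the $\sigma$-image of the segment in $X$ from $x_v$ to a point sent to~$\tilde z_v$. Homotope $\sigma$ by dragging the image of $x_v$ along $\kappa_v$. The image of the loop at $x_v$ now lifts to a path from $\tilde z_v$ to $g_v\tilde z_v$, so we may replace it by~$\gamma_v$. The load due to spokes and tails is at most a constant times $n_\sigma$.

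\emph{Step 2. There is a random transfer $\tau\colon K_0\to K_k$ whose load on the spokes and tails of $K_k$ has $\ell^\qd$ norm exponentially small in~$k$.}

Apply \eqref{eq:harmonic} with the exponent $\qd$. Since $\oE^{\qd}<1$, there is $\psi\colon G_k\to G_0$ homotopic to $\phi^k$ with $\sum_h\ell(\psi(h))^{\qd}$ exponentially small.

Let $\Psi_0\colon S_0\to G_0$ be a retraction whose fibers over the interior of an edge $e$ are arcs parallel to the dual edge $e^*$ of $T_0$. A compactly supported homotopy turns $\Psi_0$ into a piecewise linear map $\Psi$ with $\Psi|_{G_k}=\psi$. For generic $y\in e$, the fiber $\Psi^{-1}(y)$ is a $1$-manifold in $S_k$ with exactly two ends. In the universal cover, the fibers of $\Psi$ and $\Psi_0$ have the same ends. Hence $\Psi^{-1}(y)$ contains an arc $\beta_y$ homotopic to $e^*$ in $S_0$. It meets $G_k$ only in $\psi^{-1}(y)$.

The faces of $G_k$ are once-punctured disks. So $\beta_y$ is homotopic to a path in $K_k$ which has a tail at each end, uses one spoke for each crossing with $G_k$, and otherwise runs along circles.

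Define $\tau$ as follows. The loop at $x_v$ goes once around the circle of $K_k$ about~$v$. The tail at $x_v$ follows this circle to a uniformly chosen tail, and then follows that tail. For the spoke crossing $e$, choose $y\in e$ uniformly, take the path just described, delete its two tails, and extend it along the circles at its ends so that it lies in the required homotopy class.

The load on the spoke crossing an edge $h$ of $G_k$ is at most $\ell(\psi(h))$. The load on the tails at $v$ has norm $(\deg_vf^k)^{-1/q}$. This is exponentially small, because $v$ falls into a cycle containing a critical point.

\emph{Step 3.} Apply Lemma~\ref{lem:lift} to $\sigma'_k\circ\tau$, separating the loops from the other edges. The load of $\tau$ on loops is bounded in terms of $k$ alone.
\end{proof}

\subsection{Duality}
A \emph{lasso} is an edge path which follows a simple path (possibly constant), goes around a simple cycle meeting that path only at its end, and returns along the same path. A \emph{barrier} at $v\in P$ is an edge path in $T_n$ which starts at $v$, meets $P$ only at its ends, and is either a simple path to another point of $P$ or a lasso whose cycle separates $P-\{v\}$.

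\begin{lemma}\label{lem:dual}
There is a random barrier $\beta$ in $T_n$ with $\norm{\beta}_q\le2/D_n$.
\end{lemma}

\begin{proof}
Choose $v$ with $D_n(v)=D_n$. Give the edges of $T_n$ positive lengths $w$ with $\norm{w}_{\ell^\qd}=1$, and let $L$ be the least length of a barrier at~$v$. By the minimax theorem it suffices to show $L\le2/D_n$.

For $0<t<L/2$, the closed ball $B_t\subset T_n$ about $v$ contains no other point of~$P$. Using a tree of shortest paths, we see that its first homology is generated by the cycles of lassos at $v$ of length at most $2t$. None of these cycles separates $P-\{v\}$. By Alexander duality, neither does $B_t$.

So for generic $t$, one boundary component of a thin neighborhood of $B_t$ is a Jordan curve separating $v$ from $P-\{v\}$. It is homotopic to a closed curve on $G_n$ which runs over $e$ at most as many times as $e^*$ has points at distance $t$ from~$v$. Choosing $t$ uniformly gives a random curve of load at most $2w/L$. Hence $D_n\le2/L$.
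\end{proof}

\subsection{Regular levels}
The next lemma is a form of the lemma of Pliss \cite{Pl}.

\begin{lemma}\label{lem:regular}
Suppose $F_n\ge1$ for all $n$. Then there are a set $\cN$ of positive integers, with $\#(\cN\cap[1,N])\ge3N/4$ for all $N$, and numbers $c_j$ with $c_j^{1/j}\to1$, such that
\[
 E_{n-j}\le c_jE_n\quad\text{and}\quad F_{n-j}\le c_jF_n\qquad(n\in\cN,\ j\le n).
\]
Moreover, $F_n\lesssim D_n$ for $n\in\cN$.
\end{lemma}

\begin{proof}
Let $x_n$ be $\log E_n$ or $\log F_n$. This sequence is non-negative and subadditive. Put $a=\inf x_n/n$. Given $\eta,\varepsilon>0$, choose $k$ with $x_k\le(a+\eta\varepsilon)k$. For $n\ge k$ let $y_n=x_{n-k}+x_k-x_n\ge0$. By telescoping, $\sum_{n\le N}y_n\le\eta\varepsilon kN+O(1)$.

Call $n$ \emph{bad} if $y_n+y_{n-k}+\dots+y_{n-(m-1)k}>\eta km$ for some $m\le n/k$. Working down from $N$ in each residue class, we can cover the bad $n\le N$ by disjoint progressions of this kind. So there are at most $\varepsilon N+O(1)$ of them.

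If $n$ is not bad, then $x_{n-mk}\le x_n+\eta km$ for all $m\le n/k$. By subadditivity,
\[
 x_{n-j}\le x_n+\eta j+C\qquad\text{for all }j\le n,
\]
with $C$ independent of~$n$. Enlarging $C$ takes care of any finite set of~$n$. So we may assume that, for every $N$, this inequality fails for at most $2\varepsilon N$ values $n\le N$. Do this for both sequences and for $\eta=1,\frac12,\frac13,\dots$, with values of $\varepsilon$ adding up to at most $1/8$. This gives $\cN$ and the $c_j$.

Finally, fix $k$ with $\varepsilon_kc_k\le1/2$. For $n\in\cN$ with $n\ge k$, Proposition~\ref{prop:key} gives $F_n\le\frac12F_n+C_kD_{n-k}$, so $F_n\lesssim D_n$.
\end{proof}

\section{The unbounded case}\label{sec:unbounded}

This section is devoted to the following reduction.

\begin{proposition}\label{prop:reduce}
Suppose $F_n\ge1$ for all $n$, and $E_nF_n$ is unbounded. Then either there is a multi-curve $\Gamma$ with $\lambda_q(f,\Gamma)\ge1$, or there is a small map $g$ with fewer than $\#P$ marked points and $\ARCdim(J_g)\ge q$.
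\end{proposition}

Let $\cN$ be as in Lemma~\ref{lem:regular}. By counting, every integer $N\ge2$ is a sum of two elements of~$\cN$. Since $E_nF_n$ is sub-multiplicative, it is unbounded on~$\cN$. In this section, $n$ tends to infinity along a sequence in $\cN$ for which $E_nF_n\to\infty$.

\subsection{Invariant arcs}

\begin{lemma}\label{lem:arcs}
After passing to a subsequence, there is a nonempty set $\cA$ of essential arcs in $S_0$ with the following properties.
\begin{enumerate}
\item Each $a\in\cA$ is homotopic to a concatenation of $f$-lifts of arcs in $\cA$, joined at points of $P_1-P$.
\item For each $a\in\cA$ there is $k$ such that, for large $n$, the arc $a$ is represented by a random edge path $\alpha$ in $T_{n-k}$ with $\norm{\alpha}_q\lesssim_a1/F_n$.
\end{enumerate}
\end{lemma}

The set $\cA$ may be infinite, and its arcs need not be simple.

\begin{proof}
By Lemmas~\ref{lem:dual} and~\ref{lem:regular} there are random barriers $\beta_n$ in $T_n$ with $\norm{\beta_n}_q\lesssim1/F_n$. Fix $k$, and cut a sample at its visits to $P_k$. This gives at most $2\,\#P_k$ pieces. Each is a simple path with distinct ends or a lasso separating two points of $P$, so each is homotopic in $S_k$ to a simple essential arc. Call the sequence of their classes the \emph{$k$-type} of the sample. The $(k+1)$-type determines the $k$-type.

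Let $c$ be a closed curve in $S_k$. Represent it in $K_k$, apply the lift of a nearly optimal random transfer $K_0\to K_{n-k}$, and move the result to $G_n$. We get a random curve, homotopic to $c$ in $S_k$, of norm $\lesssim_cF_{n-k}\le c_kF_n$. By \eqref{eq:holder}, the expected total intersection number of $c$ with the pieces of $\beta_n$ is bounded independently of~$n$.

Apply this to a finite family of closed curves filling $S_k$. Only finitely many simple arcs have bounded intersection with such a family. By Markov's inequality, the distributions of the $k$-type are tight. Along a diagonal subsequence they converge, for every $k$, to probability measures on countable sets, and these measures are compatible. So we can choose inductively a $k$-type $b_k$ of positive limiting probability, with $b_{k+1}$ refining~$b_k$.

Let $\cA$ consist of the images under $f^k$ of the pieces of $b_k$, for all $k\ge0$. These arcs are essential, since $f^k\colon S_k\to S_0$ is a covering. A piece of $b_k$ is a concatenation of pieces of $b_{k+1}$, and applying $f^k$ gives~(1). For (2), condition $\beta_n$ to have $k$-type $b_k$, take the relevant piece, and apply~$f^k$. Each operation increases the norm by a factor bounded independently of~$n$.
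\end{proof}

\subsection{Cutting along the arcs}

\begin{lemma}\label{lem:cut}
There are a spine $G'_0$ of $S_0$, a subgraph $H\subset G'_0$, and a finite set $\cA_0\subset\cA$ with the following properties.
\begin{enumerate}
\item A closed curve $c$ lies in $Z(H)$ if and only if $i(c,a)=0$ for all $a\in\cA$.
\item For every closed curve $c$, the number of passages of its reduced representative in $G'_0$ over edges outside $H$ is $\lesssim\sum_{a\in\cA_0}i(c,a)$.
\item We have $Z(H_1)\subset Z(H)$, and $Z(H)$ does not contain every curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent arcs and closed curves by hyperbolic geodesics in $S_0$, and peripheral curves by short horocycles. These realize all intersection numbers.

Let $\cA_0\subset\cA$ be finite. The union of $P$ with its arcs is a finite graph $U$, and every component of $U$ meets~$P$. Choose a spanning forest of $U$ with exactly one point of $P$ in each tree, and collapse each tree to that point. This turns $U$ into an embedded graph $B$ with vertex set $P$ and the same complementary regions. Each edge $b$ of $B$ is homotopic to a path in $U$ that uses no edge more than twice. So
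\[
 i(c,b)\le2\sum_{a\in\cA_0}i(c,a).
\]
Add edges to $B$ to make it connected. Let $G'_0$ be the dual spine, and obtain $H$ from it by deleting the open edges dual to~$B$. A reduced curve crosses each edge $b$ exactly $i(c,b)$ times. This proves (2), and also (1) with $\cA_0$ in place of~$\cA$. By Lemma~\ref{lem:dcc} we can choose $\cA_0$ so that $Z(H)$ is minimal. Then (1) holds as stated.

For (3), let $\tilde c$ be a closed curve in $H_1$, and let $a\in\cA$. By (1), the curve $f(\tilde c)$ can be made disjoint from any finite set of arcs of~$\cA$. Lift the homotopies and use Lemma~\ref{lem:arcs}(1). This makes $\tilde c$ disjoint from a representative of~$a$. So $\tilde c\in Z(H)$. Finally, the loop around an end of an arc of $\cA$ is not in $Z(H)$.
\end{proof}

\begin{lemma}\label{lem:nodecay}
We have $\cE(H_j)\gtrsim c_j^{-q}$, uniformly in~$j$. In particular, $\cE(H_j)$ does not decay exponentially.
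\end{lemma}

\begin{proof}
Choose weighted curves $\gamma_n$ on $G_n$ with $\norm{\gamma_n^0}=1$ and $\norm{\gamma_n}\le2/E_n$. Fix~$j$. Given $a\in\cA_0$, take $k$ and $\alpha$ from Lemma~\ref{lem:arcs}(2), and move $f^j(\gamma_n)$ from $G_{n-j}$ to $G_{n-k}$. Then \eqref{eq:holder} gives
\[
 i\bigl(f^j(\gamma_n),a\bigr)\lesssim_{j,a}\frac1{E_nF_n}\longrightarrow0 .
\]
Let $\gamma'_n$ be the reduced representative of $\gamma_n$ on the spine $G'_j$ of $S_j$. Its image under $f^j$ is reduced. So by Lemma~\ref{lem:cut}(2), its load outside $H_j$ tends to~$0$. By Theorem~\ref{thm:thurston}(1) and Lemma~\ref{lem:lift},
\[
 \norm{\gamma'_n}\lesssim\norm{\gamma_n^j}\le2E_{n-j}/E_n\le2c_j ,
\]
with an implicit constant independent of~$j$.

Let $\psi\colon H_j\to G_0$ be any competitor for $\cE(H_j)$. Extend it to a map $G'_j\to G_0$ homotopic in $S_0$ to the inclusion. Then
\[
 1\le\sum_en_{\gamma'_n}(e)\,\ell(\psi(e))
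 \le\norm{\gamma'_n}\Bigl(\sum_{e\subset H_j}\ell(\psi(e))^q\Bigr)^{1/q}+o(1).
\]
Let $n\to\infty$ and take the infimum over~$\psi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduce}}
Lifting homotopies in Lemma~\ref{lem:cut}(3) gives $Z(H_{j+1})\subset Z(H_j)$ for all~$j$. By Lemma~\ref{lem:dcc}, there are $j_0$, large hulls $Y_1,\dots,Y_s$, and a multi-curve $\Gamma$ such that the following holds for $j\ge j_0$. The large components of $H_j$ are graphs $W_{j,1},\dots,W_{j,s}$ with hulls isotopic to $Y_1,\dots,Y_s$, and every annular component has its core in~$\Gamma$. Trivial components have energy~$0$.

\subsubsection*{Large components}
A preimage of a trivial graph is trivial, and a preimage of an annular graph is annular or trivial. So $f(W_{j+1,a})=W_{j,b}$ for some~$b$. The index $b$ is the only one for which $Y_a$ is isotopic to the hull of a component of $f^{-1}(Y_b)$, because disjoint large hulls are never isotopic. Thus $b$ depends only on~$a$.

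If $a$ has period $r$ under $a\mapsto b$, then $Y_a$ is periodic. Its small map $g_a$ has fewer than $\#P$ marked points, by Lemma~\ref{lem:cut}(3). Lift a fixed transfer from $W_{j_0,a}$ to a spine of $Y_a$. The lifts have bounded edge lengths and bounded loads, so \eqref{eq:harmonic} for $g_a$ gives
\[
 \limsup_{m\to\infty}\cE(W_{j_0+mr,a})^{1/m}\le\oE^q(g_a)^q .
\]
Suppose every $g_a$ has $\ARCdim(J_{g_a})<q$. Then the right side is less than~$1$. Since $\cE(f^{-1}W)\lesssim\cE(W)$, it follows that $u_j=\sum_a\cE(W_{j,a})$ decays exponentially.

\subsubsection*{Annular components}
Let $W$ be annular with core $c$, and let $m(W)$ be the least harmonic energy of a map $W\to\mathbb R/\mathbb Z$ in the class of the retraction of its hull. The cover of $G_0$ associated with $c$ has a $1$-Lipschitz retraction onto a cycle, whose length $|c|$ is the reduced length of~$c$. Hence $\cE(W)=|c|^qm(W)$.

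If $f(W)$ is also annular and $W$ covers it with degree $d'$, then lifting and rescaling gives
\[
 m(W)\le(d')^{1-q}\,m(f(W)).
\]
Here the core of $W$ is a preimage, of degree $d'$, of the core of $f(W)$. Distinct components over $f(W)$ correspond to distinct preimages.

For $c\in\Gamma$, let $m_j(c)$ be the sum of $m(W)$ over the annular components of $H_j$ with core~$c$. Let $A$ be the matrix of Example~\ref{ex:curve}. Accounting also for the annular preimages of large components, we get, coordinatewise,
\[
 m_{j+1}\le A\,m_j+C\,u_j .
\]
If also $\lambda_q(f,\Gamma)<1$, then $m_j$ decays exponentially, and so does $\cE(H_j)$. This contradicts Lemma~\ref{lem:nodecay}.\qed

\section{The bounded case}\label{sec:bounded}

We now treat the remaining possibility.

\begin{proposition}\label{prop:bounded}
Suppose $E_n$ and $F_n$ are bounded. Then $q=Q$, and $J_f$ is a Sierpi\'nski carpet with the combinatorial $Q$-Loewner property.
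\end{proposition}

The hypothesis concerns homotopy classes, and the conclusion concerns geometry. The main point is that the optimal maps stay close to~$\phi^n$. We pass to an iterate as in \S\ref{subsec:modulus}.

\subsection{Harmonic maps do not wander}
Let $\cT$ be the universal cover of $G_0$. The group $\pi_1(S_0)$ is free of rank at least $2$, so two of its axes have no common end. Hence:
\begin{itemize}
\item[$(*)$] The points of $\cT$ moved at most a given distance by each element of a fixed generating set form a bounded set.
\end{itemize}
Each map $G_n\to G_0$ homotopic to $\phi^n$ has a canonical equivariant lift, from the preimage of $G_n$ in the universal cover of $S_0$ to~$\cT$. The distance between two such lifts descends to a function on $G_n$. We call it the \emph{displacement}, and denote its maximum by $\dist(\cdot,\cdot)$.

By $(*)$ and compactness, there is a map $\psi_n$ realizing $\cE(G_n)$. It sends edges to geodesic segments. It is also \emph{balanced}: at a vertex where some edge is not collapsed, the images of the uncollapsed edges do not all leave in the same direction. Otherwise, moving the image of the vertex a small distance $t$ in that direction would save a multiple of $t$ and cost only $O(t^q)$.

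\begin{lemma}\label{lem:local}
There is $R$ such that $\dist(\psi_n,\phi^n)\le R$ for all~$n$.
\end{lemma}

\begin{proof}
Let $\chi_n\colon G_n\to G_1$ be the lift of $\psi_{n-1}$. It is balanced, since that condition is local. As $\phi$ is $\frac12$-Lipschitz,
\[
 \dist(\phi\circ\chi_n,\phi^n)\le\tfrac12\dist(\psi_{n-1},\phi^{n-1}).
\]
So it suffices to bound the displacement between $\psi_n$ and $\phi\circ\chi_n$.

Give each edge $e$ of $G_n$ the weight $w(e)=\ell(\psi_n(e))+\ell(\chi_n(e))$. By \eqref{eq:harmonic}, $\norm{w}_{\ell^q}\lesssim1$. Lift a nearly optimal random transfer $K_0\to K_{n-1}$ to a random map $K_1\to K_n$. Delete the final edge from the image of each tail. Then move the result to $G_n$, by the lift of a fixed transfer whose homotopy moves each $x_v$ within its own face. This gives a random map of bounded norm. By H\"older's inequality, some sample has total $w$-length at most a constant~$L$, counted with multiplicity.

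The image $\Xi\subset G_n$ of this sample is connected and surjects onto $\pi_1(S_1)$. For each $v\in P_1$ it meets the boundary of the face of $G_n$ containing~$v$. It also contains loops of bounded $w$-length, at a common base vertex, which represent a fixed generating set of $\pi_1(S_0)$ up to simultaneous conjugation. By $(*)$, the displacement is bounded at that vertex. It is therefore bounded on all of~$\Xi$.

Let $\Omega$ be a component of $\rs-\Xi$. It is a disk containing at most one point $v$ of $P_1$. If there is such a point, slit $\Omega$ along an arc from $v$ to $\Xi$ inside the face of $G_n$ containing~$v$. The slit disk, together with the boundary walk of $\Omega$, lifts to the universal cover of $S_1$. The boundary walk has $w$-length at most $2L$. So the lift of $\chi_n$ sends it onto a subtree $\Theta$ of diameter at most $2L$.

We claim that every vertex in $\Omega$ is sent into~$\Theta$. If not, take one whose image is farthest from~$\Theta$. Following collapsed edges towards $\Xi$, we may assume it has an uncollapsed edge. The images of all its uncollapsed edges must leave towards $\Theta$, which contradicts balance.

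The same argument applies to $\psi_n$. So the displacement at a vertex in $\Omega$ differs by at most $4L$ from its value at a point of~$\Xi$. Since $w$ is bounded, the displacement is bounded on edges too.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounded}}

\subsubsection*{Upper bounds}
Given $\delta>0$, choose $k$ so that every curve in $\Gamma_\delta$ projects to a set of diameter at least $2R+1$ in $G_k$. The lift $\psi\colon G_n\to G_k$ of $\psi_{n-k}$ stays within $R$ of $\phi^n_k$. So $e\mapsto\ell(\psi(e))$ is admissible for $\Gamma_\delta$, and
\[
 \modulus_q(\Gamma_\delta,\cV_n)\le d^k\,\cE(G_{n-k})\lesssim_\delta1 .
\]
By \S\ref{subsec:modulus} we get $q\ge Q$, and so $q=Q$.

The map $f$ is locally a homothety taking $\cV_n$ to $\cV_{n-1}$. Hence the curves crossing any annulus $B(x,2r)-B(x,r)$ have uniformly bounded modulus. Let $A,B$ be disjoint continua. Covering the smaller by balls of radius $\dist(A,B)/4$ bounds the modulus between them in terms of $\Delta=\Delta(A,B)$. For large $\Delta$, averaging over about $\log\Delta$ separated annuli improves the bound to $\lesssim(\log\Delta)^{1-q}$. This is the upper Loewner estimate.

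\subsubsection*{Lower bounds}
We use the criterion of Bourdon and Kleiner \cite[\S2]{BK}: the lower Loewner estimate follows once it holds for balls, in the following form. For each $A>0$ there are $m,L>0$ such that, for any two balls of radius $r$ at distance at most $Ar$, the curves of diameter at most $Lr$ joining them have modulus at least $m$ at all scales below~$r$.

There are random transfers $\sigma\colon G_0\to G_n$ of bounded norm. By H\"older's inequality, the expected length of $\psi_n\circ\sigma$ is bounded. Conditioning on an event of probability at least $1/2$, we may assume this length is bounded for every sample. By $(*)$ and Lemma~\ref{lem:local}, the map $\phi^n\circ\sigma$ lifts to a map of $\cT$ which moves points a bounded distance $R'$. So $\phi^{n+k}_k\circ\sigma_k$ moves the points of $G_k$ at most $R'$, for every~$k$.

Given the two balls, choose $k$ so that $\theta^k$ is comparable to a small fixed multiple of~$r$. By linear connectivity and doubling, the projections of their centers are joined in $G_k$ by an edge path $\omega$ of length $\lesssim_A1$. The random curve $s_{n+k}\circ\sigma_k\circ\omega$ joins the two balls and has diameter $\lesssim_Ar$. By Lemma~\ref{lem:lift}, its probabilities of meeting the sets in $\cV_{n+k}$ have $\ell^\qd$ norm $\lesssim_A1$. By H\"older's inequality, every admissible $\rho$ has $\norm{\rho}_{\ell^q}\gtrsim_A1$. For the boundedly many levels between scale $r$ and level $k$, a single curve suffices. This verifies the criterion.

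Finally, a space with the combinatorial Loewner property has no local cut points \cite[Proposition 2.5]{BK}. Since $J_f$ is a locally connected, nowhere dense planar continuum, it is a Sierpi\'nski carpet by Whyburn's theorem \cite{Wh}.\qed

\section{Proof of the main result and applications}\label{sec:proofs}

Propositions~\ref{prop:reduce} and~\ref{prop:bounded} show that for each $q$ with $1<q\le Q$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $F_n<1$ for some $n$, so that $f$ has a $q$-obstruction;
\item[(b)] $\lambda_q(f,\Gamma)\ge1$ for some multi-curve $\Gamma$;
\item[(c)] $\ARCdim(J_g)\ge q$ for some small map $g$ with fewer than $\#P$ marked points;
\item[(d)] $q=Q$, and $J_f$ is a Sierpi\'nski carpet with the combinatorial $Q$-Loewner property.
\end{enumerate}

\subsection{Obstructions exist}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One direction is Proposition~\ref{prop:sound}. For the other, let $1<p<Q$. We find a $p$-obstruction by induction on $\#P$. Choose $q$ with $p<q<Q$, so that (d) fails.

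In case (a), the $q$-obstruction is a $p$-obstruction, because $p^\vee>\qd$.

In case (b), note that no non-trivial curve is isotopic to one of its own iterated preimages of degree one, since $\oE^2(f)<1$. So every chain of $\#\Gamma$ successive preimages within $\Gamma$ has total degree at least~$2$. Hence $\lambda_p(f,\Gamma)>\lambda_q(f,\Gamma)\ge1$, and Example~\ref{ex:curve} applies.

In case (c), the map $g$ has a $p$-obstruction by induction. By \S\ref{subsec:small}, so does~$f$.
\end{proof}

\subsection{Computability}

\begin{proof}[Proof of Theorem~\ref{thm:compute}]
We start from the bounds $1\le Q\le2$ and run two searches in parallel, over rational $q>1$.

The first looks for a map $\psi\simeq\phi^n$ which sends vertices to rational points and has $\sum_e\ell(\psi(e))^q<1$. By \eqref{eq:harmonic} and Proposition~\ref{prop:upper}, one exists exactly when $q>Q$.

The second looks for a $q$-obstruction with rational probabilities. Here we present $H$ by a homotopically non-trivial cellular map $H\to G_0$. The graph $H_n$ is the pullback of the covering $G_n\to G_0$, and it maps to $G_0$ through~$\phi^n$. There is no need to check that $H$ embeds in $S_0$, because the proofs of Lemma~\ref{lem:lift} and Proposition~\ref{prop:sound} do not use this. By Theorem~\ref{thm:main}, the search succeeds exactly when $q<Q$.

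In both searches the candidates can be enumerated. A homotopy between maps of graphs can be verified by a finite computation, and so can a strict inequality between algebraic numbers. We therefore obtain certified upper and lower bounds converging to~$Q$. Stop when they differ by less than~$\varepsilon$.
\end{proof}

\subsection{Multi-curves and Loewner carpets}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Take $q=Q$ and induct on $\#P$. By Proposition~\ref{prop:sound} there is no $Q$-obstruction. So (a) fails, and $\lambda_Q(f^r,\Gamma)\le1$ for all $r$ and~$\Gamma$. Thus (b) gives conclusion (1), and (d) gives conclusion~(2). In case (c) we have $\ARCdim(J_g)=Q$. One of the two conclusions holds for $g$ by induction, and it passes to $f$ by \S\ref{subsec:small}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clp}]
Again take $q=Q$; we rule out (b) and~(c). By hypothesis, every cycle in the matrix of a multi-curve consists of peripheral curves. These cycles correspond to cycles in $P$, are disjoint, and have weight less than~$1$. So (b) fails.

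A periodic subsurface with fewer than $\#P$ boundary curves has a non-peripheral one. The return map sends such a curve to another, since preimages of peripheral curves are peripheral or trivial. So some non-peripheral boundary curve is periodic, contrary to hypothesis. Hence (c) fails, and (d) holds.
\end{proof}

Our proof of Theorem~\ref{thm:compute} gives no bound on the running time. It also uses planarity throughout \S\S\ref{sec:sections}--\ref{sec:bounded}, so the following remains open.

\begin{question}
Is the conformal dimension of the limit space computable for every recurrent, forward-expanding virtual endomorphism of graphs?
\end{question}

\end{document}
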